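\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\numberwithin{equation}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tinf}{\tau^{(\infty)}}

\title[Narasimhan--Simha and K\"ahler--Einstein measures]{A sharp comparison of Narasimhan--Simha and K\"ahler--Einstein measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A projective manifold of general type carries a K\"ahler--Einstein measure $\eta$ and a sequence of measures $\tau^{(m)}$, built by Narasimhan and Simha from $m$-canonical forms. We compare $\eta$ with the limit $\tinf$ of this sequence, which is Tsuji's supercanonical measure. In dimension $n$ we prove that $\tinf\geq (n+1)^{-n}\eta$, and that the constant is optimal. When the canonical bundle is ample, we prove that $\eta/\tinf$ at a point equals the volume of the unit geodesic ball around it, up to a factor depending only on $n$. No volume bound or non-collapsing is assumed, so the estimates are uniform in every degeneration. It follows that pluri-Bergman measures on a Riemann surface need not converge to the hyperbolic measure, which answers a question of Shivaprasad. The sharp inequality also holds on bounded pseudoconvex domains, where equality at one point characterizes the ball.
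\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of general type and of dimension $n\geq 1$. An $m$-canonical form $s=f(z)(dz_1\wedge\dots\wedge dz_n)^{\otimes m}$ defines a measure $|s|^{2/m}=|f|^{2/m}dV$, where $dV$ is Lebesgue measure in the coordinates $z$. The \emph{Narasimhan--Simha measure} \cite{NS68} is the pointwise maximum
$$\tau^{(m)}=\max\Big\{|s|^{2/m}\ \Big|\ s\in H^0(X,mK_X),\ \int_X|s|^{2/m}\leq 1\Big\}.$$
As $m\to\infty$, these measures converge on a Zariski open set to the \emph{supercanonical measure} $\tinf$ studied by Tsuji \cite{Tsu07} and by Berman and Demailly \cite{BD12}. See Section \ref{subsecLimit} for details.

The manifold $X$ also carries a \emph{K\"ahler--Einstein measure} $\eta$ \cite{Aub78,Yau78,EGZ09,BEGZ10}, which we normalize to have mass $\vol(K_X)$. On a Riemann surface, $\eta$ is the hyperbolic area divided by $2\pi$.

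Yau proposed to relate the large $m$ behavior of the $L^{2/m}$ theory of pluricanonical forms to K\"ahler--Einstein metrics (see the introduction of \cite{CY26}). Shivaprasad \cite{Shi20} computed the limit of $\tau^{(m)}$ on a degenerating family of Riemann surfaces for each fixed $m$. That paper leaves open the size of $\int\tau^{(m)}$ as $m\to\infty$, and asks whether the associated pluri-Bergman measures converge to the hyperbolic measure. The only general comparison that we know of is $\tinf\geq\eta/\vol(K_X)$, which follows at once from the extremal description of $\tinf$ and deteriorates as the volume grows. We prove comparisons whose constants depend only on the dimension.

Let $\rho_m$ be the Bergman density of $mK_X$ for the K\"ahler--Einstein metric, normalized by $\int_X\rho_m\,\eta=h^0(X,mK_X)$. On the unit ball $\B\subset\C^n$, the corresponding function is the constant
$$\beta_m=\frac{1}{(n+1)^n}\binom{m(n+1)-1}{n}.$$

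\begin{mainthm}\label{mainA}
Let $X$ be a projective manifold of general type and of dimension $n$. For every $m\geq1$,
$$\tau^{(m)}\geq\frac{1}{(n+1)^n}\Big(\frac{\rho_m}{\beta_m}\Big)^{1/m}\eta.$$
Consequently,
$$\tinf\geq\frac{\eta}{(n+1)^n}\qquad\text{and}\qquad\int_X\tinf\geq\frac{\vol(K_X)}{(n+1)^n}.$$
In both of the last two inequalities the constant is optimal for every $n$.
\end{mainthm}

The theorem holds more generally for klt pairs of log general type (Theorem \ref{thmA}). For $n=1$, the bound on $\tinf$ can be obtained from uniformization and a Poincar\'e series. That argument is not available in higher dimension.

The ratio $\tinf/\eta$ has no universal upper bound. Our second result shows that it measures exactly how collapsed the metric is. Suppose that $K_X$ is ample, and scale the K\"ahler--Einstein metric to have Ricci curvature $-1$. Write $B(x,r)$ for its geodesic balls.

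\begin{mainthm}\label{mainB}
There is a constant $C_n$ such that, for every projective manifold $X$ of dimension $n$ with $K_X$ ample and every $x\in X$,
$$\frac{C_n^{-1}}{\eta(B(x,1))}\leq\frac{\tinf}{\eta}(x)\leq\frac{C_n}{\eta(B(x,1))}.$$
\end{mainthm}

The upper bound is a mean value inequality. The lower bound produces pluricanonical forms that peak at $x$, and can be viewed as a partial $C^0$ estimate that survives collapse. The partial $C^0$ estimates of \cite{Tia90,DS14,LSz22,GSS26} give a bounded $m$, but require non-collapsing. In our setting $m$ cannot be bounded: by the local formulas in \cite{Shi20}, $\min\tau^{(m)}/\eta$ tends to $0$ for fixed $m$ when a curve acquires a node.

The Einstein equation is used only as an inequality. Let $\omega$ be any K\"ahler form in a rational class on a projective manifold, and suppose that the metric $2\pi\omega$ has Ricci curvature at least $-1$. Theorems \ref{thmA} and \ref{thmB} show that
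$$\inf\Big\{\int_Xe^u\omega^n\ \Big|\ u\text{ is $\omega$-plurisubharmonic},\ u(x)=0\Big\}$$
is at most $(n+1)^n$, and is comparable to $\int_{B(x,1)}\omega^n$.

Theorem \ref{mainB} can be used in both directions. Below, $\asymp$ means equality up to positive factors that depend only on $n$.

\begin{maincor}\label{mainC}
Let $X$ be a projective manifold of dimension $n$ with $K_X$ ample.
\begin{enumerate}
\item We have $\int_X\tinf\asymp\mathcal N(X)$, where $\mathcal N(X)$ is the largest number of points of $X$ with mutual distances at least $1$. Hence a set of such manifolds is Gromov--Hausdorff precompact if and only if $\int_X\tinf$ is bounded on it.
\item If $X$ is a Riemann surface of genus $g$, then
$$\int_X\tinf\asymp g+\sum_{\ell(\gamma)<1}\log\frac1{\ell(\gamma)},$$
where $\gamma$ runs over the simple closed geodesics and $\ell(\gamma)$ is the length.
\item If $F\colon\B\to X$ is holomorphic and injective, then
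$$\eta\big(B(F(0),1)\big)\geq c_n\,\frac{F^*\eta}{dV}(0),$$
where $c_n>0$ depends only on $n$.
\end{enumerate}
\end{maincor}

Consider a family of Riemann surfaces $X_t$ that degenerates to a singular stable curve. The short geodesics have length of order $1/\log|t|^{-1}$ \cite{Wol90}, so the mass of $\tinf$ grows like $\log\log|t|^{-1}$. The mass of each $\tau^{(m)}$ stays bounded \cite{Shi20}.

We next consider the \emph{pluri-Bergman measure} of \cite{Shi20}, which is
$$\mu^{(m)}=\sum_i\frac{|e_i|^2}{(\tau^{(m)})^{m-1}}.$$
Here $(e_i)$ is an orthonormal basis of $H^0(X,mK_X)$ for the Hermitian form $\int_X|s|^2/(\tau^{(m)})^{m-1}$.

\begin{mainthm}\label{mainD}
Let $K_X$ be ample. The measures $\mu^{(m)}$, rescaled to have mass $K_X^n$, converge weakly to $(dd^c\log\tinf)^n$. There is an absolute constant $\epsilon_0>0$ such that this limit differs from $\eta$ on every compact hyperbolic Riemann surface that has a closed geodesic shorter than $\epsilon_0$.
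\end{mainthm}

The convergence is a direct application of \cite{BB10}. The second statement answers Shivaprasad's question negatively in every genus $g\geq2$.

Finally, let $\Omega\subset\C^n$ be a bounded pseudoconvex domain. The density of $\tau^{(m)}$ is then the $p$-Bergman kernel of \cite{CZ22} for $p=2/m$. The density of $\tinf$ is the zero-order Bergman kernel recently studied by Chen and Yang \cite{CY26}. Let $\eta$ be the measure of the complete K\"ahler--Einstein metric \cite{CY80,MY83}.

\begin{mainthm}\label{mainE}
On a bounded pseudoconvex domain $\Omega\subset\C^n$ we have $\tinf\geq(n+1)^{-n}\eta$. Equality holds at some point if and only if $\Omega$ is biholomorphic to $\B$.
\end{mainthm}

\subsection*{Method of proof}
Fix $x$ and $m$. Let $N(a)$ be the least value of $\int_X\|s\|^{2a/m}\eta$ over the $m$-canonical forms whose pointwise norm $\|s\|$ is $1$ at $x$. Then $N(m)=1/\rho_m(x)$ and $N(1)=(\eta/\tau^{(m)})(x)$. H\"older's inequality passes from $a=m$ to $a=1$, but it costs a power of the total volume. We lower $a$ in steps instead. At each step we show that the minimizing section has a bounded first moment with respect to a function $h$ whose sublevel sets have small measure. H\"older's inequality with a weight depending on $h$ then costs only a local quantity.

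For Theorem \ref{mainA}, the function $h$ is built from envelopes with a logarithmic pole at $x$. With steps of size $1/(n+1)$, every inequality used is an equality on the ball. For Theorem \ref{mainB}, the pole is replaced by an obstacle supported in $B(x,2)$.

The moment bound rests on the convexity theorems of Berndtsson and P\u aun \cite{Ber09,BP08,BP10}, which we derive from optimal $L^2$ extension as in \cite{GZ15,HPS18}. Comparing the initial behavior of such a convex function with its slope at infinity is the method of Berndtsson and Lempert \cite{BL16}. He, Testorf and Wang \cite{HTW23} combined it with the rays of Ross and Witt Nystr\"om \cite{RW14}, which we also use. Counting jets at a point is the source of the bound $(n+1)^n$ for the volume of K\"ahler--Einstein Fano manifolds \cite{Fuj18,Zha22}; see also \cite{BB17}. A similar comparison of two slopes is used in the proof of Ehrhart's volume conjecture \cite{Ope26}. The new ingredients here are the moment bound for $L^p$ minimizers, the iteration in the exponent, and its form for collapsed metrics.

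\subsection*{Further questions}
We do not know whether $\tinf$ is proportional to $\eta$ on any compact manifold with ample canonical bundle. Corollary \ref{mainC} gives the order of growth of $\tinf$ in a degenerating family of curves, and one would like to identify the rescaled limit on a hybrid space. It is also natural to ask whether Theorem \ref{mainB} holds on singular canonical models.

\subsection*{Organization of the paper}
Section \ref{secPrelim} collects the results that we quote. Section \ref{secHolder} contains the inequality on which the rest of the paper depends. Theorem \ref{mainA} is proved in Section \ref{secSharp}, and Theorem \ref{mainB} and Corollary \ref{mainC} in Section \ref{secBalls}. Theorems \ref{mainD} and \ref{mainE} are proved in Sections \ref{secMu} and \ref{secDomains}.

\section{Preliminaries}\label{secPrelim}

\subsection{Weights and Monge--Amp\`ere measures}
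Let $X$ be a connected projective manifold of dimension $n$. We write $\Q$-line bundles additively and describe a singular metric $e^{-\phi}$ by its \emph{weight} $\phi$. A nonzero section $s$ of $mL$ gives a plurisubharmonic (psh) weight $\frac1m\log|s|^2$ on $L$. A weight $\phi$ on $K_X$ gives a measure $e^\phi$.

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and normalize Lelong numbers so that $\log|z|^2$ has Lelong number $1$ at the origin. Thus $\sigma=(dd^c|z|^2)^n$ is the multiple of Lebesgue measure with $\sigma(\B)=1$.

For a psh weight $\phi$, let $\MA(\phi)$ be the non-pluripolar product $(dd^c\phi)^n$. We say that $\phi$ has \emph{minimal singularities} if $\phi'-\phi$ is bounded above for every psh weight $\phi'$ on the same bundle. Let $P(\phi)$ be the largest psh weight below a weight $\phi$. We use the following facts about a big $\Q$-line bundle $L$.
\begin{itemize}
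\item[(P1)] If $\phi$ has minimal singularities, then $\int_X\MA(\phi)=\vol(L)$ \cite[Section 1]{BEGZ10}.
\item[(P2)] If $\phi_1,\phi_2$ are psh and $\psi=P(\min(\phi_1,\phi_2))\not\equiv-\infty$, then \cite[Lemma 3.7]{DDL18}
$$\MA(\psi)\leq\mathbf 1_{\{\psi=\phi_1\}}\MA(\phi_1)+\mathbf 1_{\{\psi=\phi_2\}}\MA(\phi_2).$$
\item[(P3)] Let $L$ be ample, let $\phi$ be smooth, and put $Z=\{P(\phi)=\phi\}$. Then $dd^c\phi\geq0$ on $Z$ and $\int_Z(dd^c\phi)^n=\vol(L)$ \cite[Section 3]{Brm09}.
\end{itemize}

\subsection{The K\"ahler--Einstein measure}
By a \emph{datum} on $X$ we mean a big $\Q$-line bundle $L$, a psh weight $\varphi$ on $L$ with minimal singularities, and a psh weight $w$ on $L-K_X$ that is smooth outside a divisor, such that
\begin{equation}\label{eqnKE}
\eta:=\MA(\varphi)=e^{\varphi-w}.
\end{equation}
Put $V=\eta(X)=\vol(L)$, and let $X^\circ$ be the set where $\varphi$ and $w$ are finite. There are two main examples.
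\begin{itemize}
\item Let $\Gamma$ be an effective $\Q$-divisor such that $(X,\Gamma)$ is klt and $L=K_X+\Gamma$ is big. Let $w$ be the weight with curvature current $[\Gamma]$. Then \eqref{eqnKE} has a unique solution with minimal singularities (see \cite{EGZ09,BEGZ10} and \cite[Theorem 1.4]{DDL18}), and $\eta$ is the K\"ahler--Einstein measure of the pair. The introduction treats the case $\Gamma=0$.
\item Let $\varphi$ be a smooth weight on an ample $L$ such that $\omega=dd^c\varphi$ is K\"ahler, and define $w$ by \eqref{eqnKE}. Then $w$ is psh exactly when the metric with K\"ahler form $2\pi\omega$ has Ricci curvature at least $-1$. In this case we call the datum \emph{smooth}.
\end{itemize}

\subsection{The Narasimhan--Simha measure}
Fix a datum. From now on $m$ is a positive integer such that $mL$ is a line bundle. For $s\in H^0(X,mL)$, put
$$q_s=|s|^{2/m}e^{-\varphi}.$$
This function is bounded because $\varphi$ has minimal singularities. On $X^\circ$ we define
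$$\frac{\tau^{(m)}}{\eta}=\max_{s\neq0}\frac{q_s}{\int_Xq_s\,\eta},\qquad \rho_m=\max_{s\neq0}\frac{q_s^m}{\int_Xq_s^m\,\eta},\qquad\frac{\tinf}{\eta}=\sup_u\frac{e^u}{\int_Xe^u\eta}.$$
The supremum is over all functions $u$ such that $\varphi+u$ is a psh weight on $L$. An empty maximum is $0$. Since $q_s\eta=|s|^{2/m}e^{-w}$, the measures $\tau^{(m)}$ agree with those of the introduction when $L=K_X$ and $w=0$. Taking $u=\log q_s$ shows that $\tau^{(m)}\leq\tinf$.

\subsection{Extension theorems and the limit of $\tau^{(m)}$}\label{subsecLimit}
We need two forms of the Ohsawa--Takegoshi theorem \cite{OT87}. The first is the optimal one \cite{Blo13,GZ15}; see \cite[Theorem 14.4]{HPS18}. For the second, see \cite[Section 1.2]{Tsu07}.
\begin{itemize}
\item[(E1)] Let $D\subset\C$ be a disk with center $\zeta_0$ and area $|D|$. Let $M$ be a line bundle on $X$, and let $\Theta$ be a psh weight on its pullback to $X\times D$. Every nonzero $s\in H^0(X,K_X+M)$ with $\int_X|s|^2e^{-\Theta(\cdot,\zeta_0)}<\infty$ is the value at $\zeta_0$ of a holomorphic map $S\colon D\to H^0(X,K_X+M)$ such that
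$$\frac1{|D|}\int_D\int_X|S|^2e^{-\Theta}\leq\int_X|s|^2e^{-\Theta(\cdot,\zeta_0)}.$$
\item[(E2)] Let $A$ be a large enough multiple of an ample line bundle. Fix a smooth weight $\phi_A$ on $A$ and a smooth volume form $dV_X$. There is a constant $C$ with the following property. For every line bundle $M$ with a psh weight $\Theta$, and every $x$ with $\Theta(x)>-\infty$, there is $s\in H^0(X,K_X+A+M)$ with $s(x)\neq0$ and
$$\int_X|s|^2e^{-\phi_A-\Theta}\leq C\,\frac{|s|^2e^{-\phi_A-\Theta}}{dV_X}(x).$$
\end{itemize}

The next lemma is essentially known, and its proof follows \cite{Tsu07,BD12}.

\begin{lem}\label{lemLimit}
For $x$ in a nonempty Zariski open subset of $X$, we have $\liminf_m\rho_m(x)>0$ and $\tau^{(m)}(x)\to\tinf(x)$. If the datum is smooth, this holds for all $x$, and $\log(\tinf/\tau^{(m)})=O(1/m)$ uniformly on $X$.
\end{lem}
\begin{proof}
By Kodaira's lemma, we can write $(m_0-1)L=A+E$ with $A$ as in (E2) and $E$ an effective divisor with canonical section $s_E$. For a smooth datum we take $E=0$. The weight $\phi_A+\log|s_E|^2$ is at most $(m_0-1)\varphi$ plus a constant, so $\varphi$ is finite outside $E$.

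Let $x\notin E$ satisfy $w(x)>-\infty$, let $m>m_0$, and let $\varphi+u$ be psh with $u(x)=0$. Apply (E2) to $M=mL-K_X-A$ and
$$\Theta=w+\log|s_E|^2+(m-m_0)(\varphi+u).$$
We get $s\in H^0(X,mL)$ with
$$q_s(x)=1,\qquad\int_Xq_s^m\,e^{-(m-m_0)u}\,\eta\leq C_x,$$
where $C_x$ does not depend on $m$ or $u$. The choice $u=0$ gives $\rho_m(x)\geq1/C_x$. For general $u$, H\"older's inequality gives
$$\int_Xq_s\,\eta\leq C_x^{1/m}\Big(\int_Xe^u\eta\Big)^{1-m_0/m}V^{(m_0-1)/m}.$$
Put $T=(\tinf/\eta)(x)$, which is finite by the sub-mean value inequality for $e^{\varphi+u}$ in a chart. Taking the infimum over $u$, we obtain
$$1\leq\frac{\tinf}{\tau^{(m)}}(x)\leq\big(C_xV^{m_0-1}T^{m_0}\big)^{1/m}.$$
For a smooth datum, $C_x$ and $T$ are bounded independently of $x$.
\end{proof}

\section{Lowering the exponent}\label{secHolder}

\subsection{Setup and notation}
Fix a datum, an integer $m$, and a point $x\in X^\circ$ that is not a base point of $mL$. Let $\mathcal S$ be the set of $s\in H^0(X,mL)$ with $q_s(x)=1$. For $a>0$, put
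$$N(a)=\min_{s\in\mathcal S}\int_Xq_s^a\,\eta.$$
The integral is continuous, homogeneous and positive on nonzero sections, so the minimum exists and is positive. By definition,
\begin{equation}\label{eqnEnds}
N(1)=\frac{\eta}{\tau^{(m)}}(x),\qquad N(m)=\frac1{\rho_m(x)}.
\end{equation}

A \emph{test family} is a collection $(\psi_\lambda)_{\lambda\in\Q_{\geq0}}$ of psh weights on $L$ with $\psi_0=\varphi$ and $\psi_\lambda\leq\varphi$. We allow $\psi_\lambda\equiv-\infty$. Its \emph{contact function} is the Borel function
$$h(y)=\sup\{\lambda\in\Q_{\geq0}\mid\psi_\lambda(y)=\varphi(y)\},\qquad y\in X^\circ.$$
For rational $\lambda$ we have
\begin{equation}\label{eqnContact}
\{h<\lambda\}\subset\{\psi_\lambda<\varphi\}.
\end{equation}

Let $\Lambda\subset\Q_{\geq0}$ be a finite set containing $0$. For $t\geq0$, put
$$\chi_t=\max_{\lambda\in\Lambda}(\psi_\lambda-\varphi+\lambda t),\qquad N_\Lambda(a,t)=\min_{s\in\mathcal S}\int_Xq_s^a\,e^{-(a-1)\chi_t}\,\eta.$$
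We have $\chi_0=0$ and $|\chi_t-\chi_{t'}|\leq|t-t'|\max\Lambda$. So $N_\Lambda(a,t)$ is continuous in $t$, and $N_\Lambda(a,0)=N(a)$.

\begin{prop}\label{propKey}
Let $1<a\leq m$. Suppose that a test family and a number $\kappa$ satisfy
\begin{equation}\label{eqnSlope}
\inf_{t>0}\frac1t\log\frac{N(a)}{N_\Lambda(a,t)}\leq\kappa\qquad\text{for every }\Lambda.
\end{equation}
Then for all $k>0$ and $\epsilon>0$,
$$N\Big(\frac{ka}{k+1}\Big)^{k+1}\leq N(a)^k\Big(1+\frac{\epsilon\kappa}{a-1}\Big)^k\int_X(1+\epsilon h)^{-k}\eta.$$
\end{prop}

We prove this after two lemmas.

\subsection{Concavity of $\log N_\Lambda(a,t)$}

\begin{lem}\label{lemConcave}
For $1\leq a\leq m$, the function $t\mapsto\log N_\Lambda(a,t)$ is concave on $[0,\infty)$.
\end{lem}
\begin{proof}
For $\zeta$ in the right half-plane, put
$$\Psi_\zeta=(a-1)\max_{\lambda\in\Lambda}(\psi_\lambda+\lambda\operatorname{Re}\zeta)+w.$$
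This is a weight on $aL-K_X$, and it is psh jointly in the point of $X$ and in $\zeta$. By \eqref{eqnKE},
\begin{equation}\label{eqnIntegrand}
q_s^a\,e^{-(a-1)\chi_t}\,\eta=|s|^{2a/m}e^{-\Psi_\zeta},\qquad t=\operatorname{Re}\zeta.
\end{equation}

Let $D$ be a disk in the right half-plane with center $\zeta_0$. Put $N_0=N_\Lambda(a,\operatorname{Re}\zeta_0)$, and let $s_0\in\mathcal S$ attain this minimum. For a holomorphic map $S\colon D\to H^0(X,mL)$ with $S(\zeta_0)=s_0$, put
$$I(S)=\frac1{|D|}\int_D\int_X|S|^{2a/m}e^{-\Psi_\zeta}.$$
Let $I_0$ be the infimum of $I(S)$. The constant map shows that $I_0<\infty$.

We claim that $I_0\leq N_0$. Given $S$ with $I(S)<\infty$, the weight
$$\Theta=\Big(1-\frac am\Big)\log|S|^2+\Psi_\zeta$$
is a psh weight on the pullback of $mL-K_X$, and $\int_X|s_0|^2e^{-\Theta(\cdot,\zeta_0)}=N_0$. Let $S'$ be the extension of $s_0$ given by (E1). If $a=m$, then $I(S')\leq N_0$ and the claim holds. If $a<m$, H\"older's inequality gives
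$$I_0\leq I(S')\leq\Big(\frac1{|D|}\int_D\int_X|S'|^2e^{-\Theta}\Big)^{a/m}I(S)^{1-a/m}\leq N_0^{a/m}I(S)^{1-a/m}.$$
Letting $I(S)$ tend to $I_0$ proves the claim.

On the other hand, homogeneity gives
$$\int_X|S(\zeta)|^{2a/m}e^{-\Psi_\zeta}\geq q_{S(\zeta)}(x)^a\,N_\Lambda(a,\operatorname{Re}\zeta).$$
The function $\zeta\mapsto\log q_{S(\zeta)}(x)$ is subharmonic and vanishes at $\zeta_0$, so its mean over $D$ is nonnegative. By Jensen's inequality,
$$\log I(S)\geq\frac1{|D|}\int_D\log N_\Lambda(a,\operatorname{Re}\zeta)$$
for every $S$. The right side is therefore at most $\log N_0$. Hence the continuous function $\log N_\Lambda(a,\operatorname{Re}\zeta)$ is superharmonic, which means that it is concave in $\operatorname{Re}\zeta$.
\end{proof}

\subsection{The first moment of a minimizer}

\begin{lem}\label{lemMoment}
In the setting of Proposition \ref{propKey}, let $s\in\mathcal S$ attain $N(a)$. Then the probability measure $\nu=q_s^a\eta/N(a)$ satisfies
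$$\int_Xh\,d\nu\leq\frac{\kappa}{a-1}.$$
\end{lem}
\begin{proof}
Put $h_\Lambda=\max\{\lambda\in\Lambda\mid\psi_\lambda=\varphi\}$. This function is bounded, and $\chi_t\geq th_\Lambda$. Using $s$ as a competitor for $N_\Lambda(a,t)$, we get
$$G(t):=\log\frac{N(a)}{N_\Lambda(a,t)}\geq-\log\int_Xe^{-(a-1)th_\Lambda}d\nu.$$
Both sides vanish at $t=0$, and $G$ is convex by Lemma \ref{lemConcave}. Therefore
$$(a-1)\int_Xh_\Lambda\,d\nu\leq\lim_{t\to0^+}\frac{G(t)}t=\inf_{t>0}\frac{G(t)}t\leq\kappa.$$
Let $\Lambda$ increase to $\Q_{\geq0}$ and apply the monotone convergence theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propKey}]
Let $s$ be as in Lemma \ref{lemMoment}. That lemma shows in particular that $h$ is finite almost everywhere. Put $\theta=k/(k+1)$, and write
$$q_s^{\theta a}=\big(q_s^a(1+\epsilon h)\big)^\theta\big((1+\epsilon h)^{-k}\big)^{1-\theta}.$$
By H\"older's inequality,
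$$N(\theta a)\leq\int_Xq_s^{\theta a}\eta\leq\Big(N(a)\int_X(1+\epsilon h)\,d\nu\Big)^\theta\Big(\int_X(1+\epsilon h)^{-k}\eta\Big)^{1-\theta}.$$
Now apply Lemma \ref{lemMoment} and raise both sides to the power $k+1$.
\end{proof}

\section{The sharp lower bound for $\tau^{(m)}$}\label{secSharp}

\subsection{Setup and notation}
We keep the notation of Section \ref{secHolder}. For integers $j\geq n+1$, put
\begin{equation}\label{eqnBj}
b_j=(n+1)^n\binom{j-1}{n}^{-1}=(n+1)^n\int_\B(1-|z|^2)^{j-n-1}\sigma.
\end{equation}
Thus $b_{n+1}=(n+1)^n$ and $b_{m(n+1)}=1/\beta_m$. The following statement contains the inequalities of Theorem \ref{mainA}.

\begin{thm}\label{thmA}
For any datum, the sequence
\begin{equation}\label{eqnMonotone}
\Big(\frac1{b_j}N\Big(\frac j{n+1}\Big)\Big)^{1/j},\qquad n+1\leq j\leq m(n+1),
\end{equation}
is nondecreasing. Moreover, $\tau^{(m)}\geq(n+1)^{-n}(\rho_m/\beta_m)^{1/m}\eta$ on $X^\circ$, and $\tinf\geq(n+1)^{-n}\eta$ on the Zariski open set of Lemma \ref{lemLimit}.
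\end{thm}

Choose coordinates $z$ centered at $x$ and a trivialization of $L$, both defined on a neighborhood of $\{|z|\leq1\}$. Let $C_0$ be an upper bound for $\varphi$ and $w$ on this ball. For $\lambda\in\Q_{\geq0}$, put
$$\psi_\lambda=\sup\{\psi\mid\psi\text{ is psh},\ \psi\leq\varphi,\ \psi\text{ has Lelong number at least }\lambda\text{ at }x\}.$$
For each such $\psi$, the maximum of $\psi$ on $\{|z|=r\}$ is convex in $\log r$. It follows that
\begin{equation}\label{eqnPole}
\psi_\lambda\leq\lambda\log|z|^2+C_0\qquad\text{on }\{|z|<1\}.
\end{equation}
The upper semicontinuous regularization of $\psi_\lambda$ also satisfies \eqref{eqnPole} and lies below $\varphi$. So it equals $\psi_\lambda$, and $(\psi_\lambda)$ is a test family. Let $h$ be its contact function.

\subsection{Sublevel sets of $h$}

\begin{lem}\label{lemVolume}
For every $\lambda>0$ we have $\eta(\{h<\lambda\})\leq\lambda^n$.
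\end{lem}
\begin{proof}
We may assume that $\lambda$ is rational and that $\lambda^n<V$. Let $\pi\colon\tilde X\to X$ be the blowup of $x$, with exceptional divisor $E$. Vanishing to order $k\lambda$ at $x$ imposes at most $(k\lambda)^n/n!+O(k^{n-1})$ conditions on the sections of $kL$. Hence
$$\vol(\pi^*L-\lambda E)\geq V-\lambda^n>0.$$

The map $\psi\mapsto\pi^*\psi-\lambda\log|s_E|^2$ identifies the psh weights on $L$ that have Lelong number at least $\lambda$ at $x$ with the psh weights on $\pi^*L-\lambda E$. It preserves non-pluripolar mass. Since $\varphi$ has minimal singularities, each such $\psi$ lies below $\varphi$, and hence below $\psi_\lambda$, after we subtract a constant. So the image of $\psi_\lambda$ has minimal singularities, and (P1) gives
$$\int_X\MA(\psi_\lambda)\geq V-\lambda^n.$$

The definition of $\psi_\lambda$ shows that $\psi_\lambda=P(\min(\varphi,\psi_\lambda+1))$. The set $\{\psi_\lambda=\psi_\lambda+1\}$ is pluripolar, so (P2) gives $\MA(\psi_\lambda)\leq\mathbf 1_{\{\psi_\lambda=\varphi\}}\eta$. Thus $\eta(\{\psi_\lambda=\varphi\})\geq V-\lambda^n$. Since $\eta(X)=V$, the lemma follows from \eqref{eqnContact}.
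\end{proof}

\subsection{Asymptotics of $N_\Lambda(a,t)$}

\begin{lem}\label{lemSlope}
For $1<a\leq m$, condition \eqref{eqnSlope} holds with $\kappa=n$.
\end{lem}
\begin{proof}
On the ball $U_t=\{|z|^2<e^{-t}\}$, inequality \eqref{eqnPole} gives $\psi_\lambda+\lambda t\leq C_0$ for every $\lambda$. Let $s\in\mathcal S$. By \eqref{eqnIntegrand} and the sub-mean value inequality,
$$\int_Xq_s^a\,e^{-(a-1)\chi_t}\eta\geq e^{-aC_0}\int_{U_t}|s|^{2a/m}dV\geq e^{-aC_0}e^{a\varphi(x)}\frac{\pi^n}{n!}e^{-nt}.$$
So $N_\Lambda(a,t)\geq ce^{-nt}$ with $c>0$ independent of $t$. Now let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $k$ be an integer with $n+1\leq k<m(n+1)$. We apply Proposition \ref{propKey} with
$$a=\frac{k+1}{n+1},\qquad\epsilon=\frac1{n+1},\qquad\kappa=n.$$
For these values,
$$1+\frac{\epsilon\kappa}{a-1}=\frac k{k-n}=\frac{b_k}{b_{k+1}}.$$
The function $(1+\epsilon\lambda)^{-k}$ decreases to $0$, so Lemma \ref{lemVolume} gives
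$$\int_X(1+\epsilon h)^{-k}\eta\leq\int_0^\infty\frac{n\lambda^{n-1}d\lambda}{(1+\epsilon\lambda)^k}=(n+1)^n\frac{n!\,(k-n-1)!}{(k-1)!}=b_k.$$
The conclusion of the proposition becomes
$$\Big(\frac1{b_k}N\Big(\frac k{n+1}\Big)\Big)^{k+1}\leq\Big(\frac1{b_{k+1}}N\Big(\frac{k+1}{n+1}\Big)\Big)^k.$$
This is the monotonicity of \eqref{eqnMonotone}.

Comparing the first and last terms of \eqref{eqnMonotone}, we get $N(1)\leq(n+1)^n(\beta_mN(m))^{1/m}$. By \eqref{eqnEnds}, this is the bound on $\tau^{(m)}$ at $x$. At a base point of $mL$ the bound is trivial, because $\rho_m$ vanishes there. Finally, $\beta_m^{1/m}\to1$, so the bound on $\tinf$ follows from Lemma \ref{lemLimit}.
\end{proof}

\subsection{Optimality of the constant}
Let $L=K_X$ and $w=0$, and let $F\colon\B\to X$ be holomorphic and injective. If $\varphi+u$ is psh, then $F^*(e^u\eta)$ has a psh density and has mass at most $\int_Xe^u\eta$. The sub-mean value inequality gives
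\begin{equation}\label{eqnChart}
F^*\tinf\leq\sigma\qquad\text{at the origin}.
\end{equation}

On $\B$ we have $\eta=(n+1)^n(1-|z|^2)^{-n-1}\sigma$. Compact smooth quotients of $\B$ exist in every dimension \cite{Bor63}. Their fundamental groups are residually finite, so they have finite covers of arbitrarily large injectivity radius. Given $r<1$, we can therefore choose a compact quotient $X$ such that every covering map $\pi\colon\B\to X$ is injective on $r\B$. Any point of $X$ is $\pi(0)$ for some such $\pi$. Applying \eqref{eqnChart} to $F(z)=\pi(rz)$, we get
$$\tinf\leq r^{-2n}(n+1)^{-n}\eta\qquad\text{on }X.$$
Letting $r\to1$ completes the proof of Theorem \ref{mainA}.

\section{Comparison with the volume of unit balls}\label{secBalls}

\subsection{Setup and notation}
In this section the datum is smooth, so $\eta=\omega^n$. Balls and the Laplacian $\Delta$ refer to the metric with K\"ahler form $2\pi\omega$. Thus $\operatorname{tr}_\omega dd^cf=\frac12\Delta f$. Put
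$$v(x)=\eta(B(x,1)).$$
The letters $C$ and $c$ denote positive constants that depend only on $n$, and $C$ may change from line to line. We use the Bishop--Gromov inequality freely. The following statement contains Theorem \ref{mainB}.

\begin{thm}\label{thmB}
For every smooth datum and every $x\in X$,
$$C^{-1}v(x)\leq\frac{\eta}{\tinf}(x)\leq Cv(x).$$
\end{thm}

Fix $x$ and write $v=v(x)$. We take $m$ large enough that $x$ is not a base point of $mL$, and use the notation of Section \ref{secHolder}.

\subsection{A mean value inequality}

\begin{lem}\label{lemMean}
There is a constant $c$ such that, for all $s\in\mathcal S$ and $a\geq1$,
$$\int_{B(x,1)}q_s^a\,\eta\geq c\,a^{-n}v.$$
\end{lem}
\begin{proof}
For $\delta>0$, the function $f=(q_s^m+\delta)^{a/m}$ is smooth. Since $\log(|s|^2+\delta e^{m\varphi})$ is psh, we have $dd^c\log f\geq-a\omega$. Hence $\Delta f\geq-2naf$, and $e^{\sqrt{2na}\,y}f$ is subharmonic on $X\times\R$, where $y$ is the coordinate on $\R$.

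This product is complete and has Ricci curvature at least $-1$. By the inequality of Li and Schoen \cite[Theorem 2.1]{LS84}, the value of a nonnegative subharmonic function at the center of a ball of radius $r\leq1$ is at most $C$ times its mean over the ball. We take the center $(x,0)$ and $r=a^{-1/2}$. This ball lies in $B(x,r)\times(-r,r)$ and contains $B(x,r/2)\times(-r/2,r/2)$. Therefore
$$1\leq f(x)\leq\frac{C}{\eta(B(x,r/2))}\int_{B(x,r)}f\eta\leq\frac{Ca^n}{v}\int_{B(x,1)}f\eta.$$
Now let $\delta\to0$.
\end{proof}

With this constant $c$, put
$$Q(a)=\log\frac{a^nN(a)}{cv},\qquad a\geq1.$$
By Lemma \ref{lemMean}, $Q(a)\geq0$. For $a=1$ and $m\to\infty$, this is the first inequality of Theorem \ref{thmB}. It remains to bound $Q(1)$ from above.

\subsection{A test family at unit scale}
By Cheeger and Colding \cite[Theorem 6.33]{CC96}, there is a smooth function $f\colon X\to[0,1]$ such that $f=1$ on $B(x,1)$, the support of $f$ lies in $B(x,2)$, and $|\Delta f|\leq C$. We use the test family
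$$\psi_\lambda=P(\varphi-\lambda f).$$
Let $h$ be its contact function.

\begin{lem}\label{lemObstacle}
For every $\lambda>0$ we have $\eta(\{h<\lambda\})\leq C(1+\lambda)^nv$. For $1<a\leq m$, condition \eqref{eqnSlope} holds with $\kappa=Q(a)$.
\end{lem}
\begin{proof}
We may assume that $\lambda$ is rational. Put $Z=\{\psi_\lambda=\varphi-\lambda f\}$. By (P3), the form $\omega-\lambda dd^cf$ is semipositive on $Z$. Its trace is at most $n+C\lambda$. The inequality of arithmetic and geometric means then gives
$$(\omega-\lambda dd^cf)^n\leq C(1+\lambda)^n\eta\qquad\text{on }Z.$$
On $Z\setminus B(x,2)$ this form equals $\omega$, and $\psi_\lambda=\varphi$. Using (P3) again, we get
$$V=\int_Z(\omega-\lambda dd^cf)^n\leq\eta(\{\psi_\lambda=\varphi\})+C(1+\lambda)^n\eta(B(x,2)).$$
Since $\eta(B(x,2))\leq Cv$, the first claim follows from \eqref{eqnContact}.

On $B(x,1)$ we have $\psi_\lambda\leq\varphi-\lambda$ for all $\lambda$, so $\chi_1=0$ there. Lemma \ref{lemMean} gives $N_\Lambda(a,1)\geq ca^{-n}v$. Taking $t=1$ in \eqref{eqnSlope} proves the second claim.
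\end{proof}

The bound $\kappa=Q(a)$ involves the quantity that we want to estimate. It will enter only through its logarithm, and this allows the iteration to close.

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{lemObstacle},
$$\int_X(1+h)^{-n-1}\eta=(n+1)\int_0^\infty\frac{\eta(\{h<\lambda\})}{(1+\lambda)^{n+2}}\,d\lambda\leq Cv.$$
Put $\theta=(n+1)/(n+2)$, and let $\theta^{-1}\leq a\leq m$. Then $1/(a-1)\leq n+1$. Proposition \ref{propKey}, with $k=n+1$ and $\epsilon=1$, gives
$$\log\frac{N(\theta a)}v\leq\theta\log\frac{N(a)}v+\theta\log\big(1+(n+1)Q(a)\big)+C.$$
For $Q\geq0$ we have $\log(1+(n+1)Q)\leq\frac{1-\theta}2Q+C$. With $\theta'=(1+\theta)/2<1$, we obtain
\begin{equation}\label{eqnRecursion}
Q(\theta a)\leq\theta'Q(a)+n\log a+C.
\end{equation}

The function $Q$ depends on $m$. For integers $i\geq0$, put
$$Q_i=\limsup_{m\to\infty}Q(\theta^{-i}).$$
H\"older's inequality gives $N(a)\leq N(m)^{a/m}V^{1-a/m}$, and $N(m)=1/\rho_m(x)$ is bounded as $m\to\infty$ by Lemma \ref{lemLimit}. Hence
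$$0\leq Q_i\leq ni\log\theta^{-1}+\log\frac V{cv}.$$
In particular $(\theta')^iQ_i\to0$ as $i\to\infty$. By \eqref{eqnRecursion}, $Q_{i-1}\leq\theta'Q_i+Ci$ for $i\geq1$. Iterating this gives
$$Q_0\leq C\sum_{i\geq1}i(\theta')^{i-1},$$
and the right side depends only on $n$. By \eqref{eqnEnds} and Lemma \ref{lemLimit}, $(\eta/\tinf)(x)=cv\,e^{Q_0}$. This proves the theorem.
\end{proof}

\subsection{The total mass of $\tinf$}\label{subsecMass}

\begin{proof}[Proof of Corollary \ref{mainC}]
(1) By Theorem \ref{mainB}, $\int_X\tinf\asymp\int_X\eta/v$. Let $x_1,\dots,x_{\mathcal N}$ be a largest set of points with mutual distances at least $1$. The balls $B(x_i,1)$ cover $X$, and the balls $B(x_i,1/2)$ are disjoint. For $y\in B(x_i,1)$ we have
$$v(y)\asymp\eta(B(x_i,1))\asymp\eta(B(x_i,1/2)).$$
Hence $\int_X\eta/v\asymp\mathcal N$. The diameter of $X$ is at most $\mathcal N$. Conversely, the Bishop--Gromov inequality bounds $\mathcal N$ in terms of $n$ and the diameter. The last statement now follows from Gromov's precompactness theorem.

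(2) We use the collar theorem \cite[Chapter 4]{Bus92}. There are at most $3g-3$ simple closed geodesics of length $\ell\leq2\operatorname{arcsinh}1$. They have disjoint collars
$$\{|r|\leq W\}\times\R/\mathbb Z,\qquad\sinh W\,\sinh(\ell/2)=1,$$
with metric $dr^2+\ell^2\cosh^2r\,dy^2$. Outside the collars the injectivity radius is at least $\operatorname{arcsinh}1$, so $v\asymp1$ there. On a collar, $v\asymp\ell\cosh r$, which is also the density of the area. So a collar contributes an amount $\asymp W\asymp1+\max(0,\log\ell^{-1})$ to $\int_X\eta/v$. The rest of $X$ contributes at most $Cg$. Since $v\leq C$ everywhere, the whole integral is at least $g/C$.

(3) Combine \eqref{eqnChart} with the lower bound in Theorem \ref{mainB}.
\end{proof}

\section{Limit of $\mu^{(m)}$ as $m\to\infty$}\label{secMu}

We prove Theorem \ref{mainD}. Let $L=K_X$ be ample and let $w=0$.

\subsection{The limiting measure}
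For large $m$, the weight $\phi_m=\log\tau^{(m)}$ is continuous and psh. Put $\phi=\log\tinf$. By Lemma \ref{lemLimit}, $\phi_m=\phi+O(1/m)$ uniformly, so $\phi$ is also continuous and psh.

Let $f$ be a continuous function on $X$, and let $e_1,\dots,e_M$ be the orthonormal basis used to define $\mu^{(m)}$. For $t\in\R$, put
$$J_m(t)=-\frac1{mM}\log\det\Big(\int_Xe_i\overline{e_j}\,e^{-(m-1)\phi_m-mtf}\Big)_{i,j}.$$
Then $J_m(0)=0$ and $J_m'(0)=\frac1M\int_Xf\mu^{(m)}$. The determinant equals
$$\frac1{M!}\int_{X^M}\big|\det(e_i(y_j))\big|^2\prod_je^{-(m-1)\phi_m(y_j)-mtf(y_j)},$$
so $J_m$ is concave by H\"older's inequality.

The ratio of $e^{-(m-1)\phi_m}$ to $e^{-m\phi}\eta$ is bounded above and below independently of $m$. So, up to $O(1/m)$, we may compute $J_m(t)-J_m(0)$ with the norms $\int_X|s|^2e^{-m(\phi+tf)}\eta$. Let $\mathcal E$ be the Monge--Amp\`ere energy, that is, the primitive of $\MA$. By Berman and Boucksom \cite[Theorems A and B]{BB10},
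$$J_m(t)\to\frac1V\big(\mathcal E(P(\phi+tf))-\mathcal E(\phi)\big),$$
and the limit is differentiable at $t=0$ with derivative $\frac1V\int_Xf\,\MA(\phi)$. By concavity, $J_m'(0)$ converges to this derivative. Thus $\frac VM\mu^{(m)}\to\MA(\phi)$ weakly.

\subsection{Comparison with the hyperbolic measure}
Suppose that $\MA(\phi)=\eta=\MA(\varphi)$. By uniqueness for the Monge--Amp\`ere equation \cite[Theorem A]{BEGZ10}, $\phi-\varphi$ is constant. Theorem \ref{mainB} then gives
$$\max_Xv\leq C_n^2\min_Xv.$$
Let $X$ be a Riemann surface whose shortest closed geodesic has length $\ell<1$. By Section \ref{subsecMass}, $v\asymp\ell$ on this geodesic, while $v\asymp1$ outside the collars. The inequality above therefore fails when $\ell$ is less than an absolute constant. This completes the proof of Theorem \ref{mainD}.

\section{Pseudoconvex domains}\label{secDomains}

We prove Theorem \ref{mainE}. Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain. By \cite{CY80,MY83}, there is a smooth strictly psh function $\varphi$ such that $dd^c\varphi$ is complete and
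$$\eta=(dd^c\varphi)^n=e^\varphi dV.$$
By elliptic regularity, $\varphi$ is real analytic. It is bounded below, by the Schwarz lemma for volume forms \cite{MY83} applied to the inclusion of $\Omega$ in a large ball. We define $q_s$, $\tau^{(m)}$, $\tinf$ and $N(a)$ as before, with $w=0$ and with holomorphic functions in place of sections. Fix $x\in\Omega$.

\subsection{The inequality}

\begin{lem}\label{lemDomain}
The sequence \eqref{eqnMonotone} is nondecreasing for $\Omega$.
\end{lem}
\begin{proof}
Exhaust $\Omega$ by smoothly bounded strictly pseudoconvex domains $\Omega'\Subset\Omega$ that contain $x$. We keep the same function $\varphi$ on each $\Omega'$. By Montel's theorem and Fatou's lemma, the minima in Section \ref{secHolder} are attained on $\Omega'$, and $N(a)$ for $\Omega'$ increases to $N(a)$ for $\Omega$. So it is enough to treat $\Omega'$.

Statement (E1) holds for holomorphic functions on $\Omega'\times D$ \cite{Blo13,GZ15}. Hence the proofs of Proposition \ref{propKey} and Lemma \ref{lemSlope} apply on $\Omega'$. Only Lemma \ref{lemVolume} needs a different argument.

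Let $G$ be the pluricomplex Green function of $\Omega'$ with $G=\log|z-x|^2+O(1)$ near $x$. It tends to $0$ at $\partial\Omega'$. For rational $\lambda>0$ we have $\varphi+\lambda G\leq\psi_\lambda\leq\varphi$. So $\psi_\lambda$ is bounded away from $x$, and $\psi_\lambda-\varphi\to0$ at $\partial\Omega'$. By \eqref{eqnPole}, we also have $\psi_\lambda=\lambda\log|z-x|^2+O(1)$ near $x$.

Demailly's comparison theorem \cite{Dem93} shows that $(dd^c\psi_\lambda)^n$ has mass $\lambda^n$ at $x$. The set $U=\{\psi_\lambda<\varphi\}$ is open, and by balayage \cite{BT82} this measure vanishes on $U\setminus\{x\}$. For large $T$, the bounded function $\psi'=\max(\psi_\lambda,-T)$ differs from $\psi_\lambda$ only near $x$, and $\{\psi'<\varphi\}=U$. The comparison principle \cite{BT82} and Stokes' theorem give
$$\eta(U)\leq\int_U(dd^c\psi')^n=\lambda^n.$$
By \eqref{eqnContact}, this is Lemma \ref{lemVolume} for $\Omega'$. The proof of Theorem \ref{thmA} now applies.
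\end{proof}

Let $\varphi+u$ be psh with $u(x)=0$, and let $1\leq a\leq m$. We apply the Ohsawa--Takegoshi theorem on $\Omega$ \cite{OT87} to the point $x$ and the psh function $(m-a)(\varphi+u)+(a-1)\varphi$. This gives a holomorphic function $s$ with
$$q_s(x)=1,\qquad\int_\Omega q_s^m\,e^{-(m-a)u}\eta\leq C_x,$$
where $C_x$ depends only on $\Omega$ and $x$. The choice $u=0$ shows that $N(m)\leq C_x$. For general $u$, H\"older's inequality gives
$$N(a)\leq C_x^{a/m}\Big(\int_\Omega e^{au}\eta\Big)^{1-a/m}.$$
The case $a=1$ shows that $\tau^{(m)}\to\tinf$, as in \cite{CY26}.

Now let $m\to\infty$ in Lemma \ref{lemDomain}. The bound on $N(m)$ gives $\tinf\geq(n+1)^{-n}\eta$. The bound on $N(a)$ gives
\begin{equation}\label{eqnTest}
\Big(\frac{\eta}{(n+1)^n\tinf}(x)\Big)^a\leq\frac1{b_j}\int_\Omega e^{au}\eta,\qquad a=\frac j{n+1},\quad j\geq n+1.
\end{equation}

\subsection{The case of equality}
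On $\B$ we have $\tinf=\sigma=(n+1)^{-n}\eta$ at the origin. Both measures are biholomorphically invariant, so equality holds everywhere. For the converse, we look for one $u$ and one $j$ that make the right side of \eqref{eqnTest} less than $1$.

Choose Bochner coordinates $z$ centered at $x$ \cite{Boc47}. In these coordinates $dd^c\varphi=(n+1)dd^c\phi$, where $\phi-|z|^2$ is a convergent sum of terms of bidegree $(p,q)$ with $p,q\geq2$. Write $\phi''$ for the complex Hessian. By the Einstein equation, $\log\det\phi''-(n+1)\phi$ is pluriharmonic. Its Taylor series contains only terms with $p,q\geq1$, so it vanishes. Thus
\begin{equation}\label{eqnBochner}
\det\phi''=e^{(n+1)\phi},\qquad\eta=(n+1)^ne^{(n+1)\phi}\sigma.
\end{equation}
The function $\phi_0=-\log(1-|z|^2)$ also solves the first equation.

\begin{lem}\label{lemExpansion}
Suppose that the germs of $\phi$ and $\phi_0$ differ. Then there are $d\geq4$ and $\gamma>0$ such that, for every small $r>0$,
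$$\int_{|z|<r}e^{-k\phi}\sigma=\big(1-\gamma k^{2-d}+o(k^{2-d})\big)\int_\B e^{-k\phi_0}\sigma\qquad\text{as }k\to\infty.$$
\end{lem}
\begin{proof}
Put $f=\phi-\phi_0$. Let $H=\sum H_{pq}$ be its lowest nonzero homogeneous part, split by bidegree, and let $d$ be its degree. Here $p,q\geq2$ and $p+q=d$. Put $\Box=\sum_i\partial_i\bar\partial_i$ and $\Box_0f=\operatorname{tr}((\phi_0'')^{-1}f'')$. Expanding the logarithm of the determinant in \eqref{eqnBochner}, we get
\begin{equation}\label{eqnLinearized}
\Box_0f-(n+1)f=\tfrac12|H''|^2+O(|z|^{2d-3}),
\end{equation}
where $|H''|$ is the Hilbert--Schmidt norm. Since $d-2<2d-4$, the terms of degree $d-2$ give $\Box H=0$. So each $H_{pq}$ is harmonic.

Let $f^\sharp$ be the average of $f$ over the unitary group. It is a power series in $|z|^2$ without constant term. The operator $\Box_0-(n+1)$ commutes with this averaging. For $l\geq1$, it sends $|z|^{2l}$ to $l(l+n-1)|z|^{2l-2}$ plus terms of higher order. Averaging \eqref{eqnLinearized} therefore gives
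$$f^\sharp=R+O(|z|^{2d}),$$
where $R$ is the multiple of $|z|^{2d-2}$ for which $\Box R$ is the average of $\frac12|H''|^2$.

Let $\E$ denote the mean for the Gaussian measure $\pi^{-n}e^{-|z|^2}dV$. Integration by parts gives
$$\E[\Box R]=(d-1)\E[R],\qquad\E|H_{pq}''|^2=pq\,\E|H_{pq}|^2,$$
where the second identity uses that $H_{pq}$ is harmonic. Terms with different values of $p-q$ are orthogonal. Hence
$$\gamma:=\E[R]-\tfrac12\E[H^2]=\frac12\sum\Big(\frac{pq}{d-1}-1\Big)\E|H_{pq}|^2=\sum\frac{(p-1)(q-1)}{2(d-1)}\E|H_{pq}|^2>0.$$

Take $r$ so small that $|f|\leq\phi_0/2$ on $\{|z|<r\}$. On this ball,
$$e^{-k\phi}=e^{-k\phi_0}\big(1-kf+\tfrac12k^2f^2\big)+O\big(k^3|z|^{3d}e^{-k\phi_0/2}\big).$$
When we integrate the linear term, we may replace $f$ by $f^\sharp$. Now divide by $\int_\B e^{-k\phi_0}\sigma$ and substitute $z=k^{-1/2}z'$. The constant term contributes $1$, up to an exponentially small error. The linear and quadratic terms contribute $-k^{2-d}(\E[R]+o(1))$ and $\frac12k^{2-d}(\E[H^2]+o(1))$. The remainder contributes $O(k^{3-3d/2})$, which is $o(k^{2-d})$.
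\end{proof}

\begin{proof}[End of the proof of Theorem \ref{mainE}]
Suppose that equality holds at $x$. We first show that $\phi=\phi_0$ near $x$.

Put $\Phi=(n+1)\phi$, and choose a coordinate ball $U$ around $x$ with $\Phi\geq|z|^2$ on $\overline U$. Choose $\delta>0$ with $\Phi\geq3\delta$ on $\partial U$. Then choose $0<\epsilon<1$ so small that the function
$$u_0=-\delta-\epsilon\big(\varphi-\inf_\Omega\varphi\big)$$
is at least $-2\delta$ on $\overline U$. Define $u=\max(-\Phi,u_0)$ on $U$, and $u=u_0$ on $\Omega\setminus U$. Since $\varphi-\Phi$ is pluriharmonic and $u=u_0$ near $\partial U$, the function $\varphi+u$ is psh.

We have $u=-\Phi$ near $x$, and $u$ is bounded above by a negative constant outside any neighborhood of $x$. Moreover, $\int_\Omega e^{u/\epsilon}\eta<\infty$, because $\Omega$ has finite Lebesgue measure. So the integral of $e^{au}\eta$ outside $\{|z|<r\}$ decays exponentially as $a\to\infty$.

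Put $a=j/(n+1)$ and $k=j-n-1$. Near $x$ we have $e^{au}\eta=(n+1)^ne^{-k\phi}\sigma$ by \eqref{eqnBochner}. If the germs of $\phi$ and $\phi_0$ differ, then Lemma \ref{lemExpansion} and \eqref{eqnBj} give $\int_\Omega e^{au}\eta<b_j$ for large $j$. This contradicts \eqref{eqnTest}.

Thus the metric has constant negative holomorphic sectional curvature near $x$, and by analyticity everywhere. Since it is complete, there is a holomorphic covering $\pi\colon\B\to\Omega$ with $\pi(0)=x$ that is a local isometry.

Consider the probability measure $\pi_*\sigma$. Up to a constant factor, its density is locally the sum of the squared moduli of the Jacobians of the branches of $\pi^{-1}$. This sum is integrable, so it converges locally uniformly and its logarithm is psh. Hence $\pi_*\sigma\leq\tinf$. At $x$, the branch through the origin contributes $(n+1)^{-n}\eta$, and every other branch contributes a positive amount. Equality at $x$ therefore forces $\pi$ to have one sheet, so $\pi$ is a biholomorphism.
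\end{proof}

\end{document}
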